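\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,a4wide,enumerate}

\title{Non-Archimedean stationary measures and the Poisson boundary of linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\bG}{\mathbf G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\prob}{\mathsf P}
\newcommand{\E}{\mathsf E}
\newcommand{\e}{\varepsilon}
\newcommand{\na}{\mathsf{na}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\diamant}{\medskip\begin{center}$\diamond$\end{center}\medskip}
\newcommand{\step}[2]{\medskip\noindent\emph{Step #1. #2}\smallskip}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ord}{ord}
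\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\supp}{Supp}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We show that the Poisson boundary of a finitely generated Zariski dense
subgroup of a simple group over a function field of characteristic zero is
given by the Oseledets flag at a single place, namely any place where the
subgroup is unbounded. No discreteness is required. Together with the known
case of number fields, this identifies the Poisson boundary of every finitely
generated complex linear group with connected reductive Zariski closure, under
a first moment condition. We also obtain the asymptotics of the entropy and of
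the dimension of the stationary measure in a degenerating algebraic family of
$\SL(2,\C)$ representations.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Consider a random walk $R_n=g_1\cdots g_n$ on a finitely generated group
$\Gamma$, with independent increments of law $\mu$. Writing $|g|$ for the word
length, we assume throughout that:
\begin{itemize}
\item[(A1)] no proper subgroup of $\Gamma$ contains $\supp(\mu)$;
\item[(A2)] $\sum_g\mu(g)\,|g|<\infty$.
\end{itemize}
The \emph{Poisson boundary} of $(\Gamma,\mu)$ is the probability space which
records all the asymptotic behavior of the trajectory. Its bounded measurable
functions correspond to the bounded harmonic functions of the walk. A central
problem of the theory is to identify it with a concrete space.

When $\Gamma$ is a group of matrices over a complete valued field $k$, there is
a natural candidate. Let $\lambda_1>\dots>\lambda_s$ be the distinct Lyapunov
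exponents. The \emph{Oseledets flag} $\xi=(\xi_1\subset\dots\subset\xi_s=k^d)$
is defined by
\begin{equation}\tag{1}\label{eq:flag}
\xi_i=\Big\{v\in k^d,\ \limsup_{n\to\infty}\frac1n\log\norm{R_n^{-1}v}\le-\lambda_i\Big\},
\end{equation}
and its law $\nu$ is a stationary measure on a flag variety. Following the work
of Furstenberg on lattices \cite{F71}, Ledrappier \cite{L85} proved that $\nu$
is the Poisson boundary when $\Gamma$ is a discrete group of real or complex
matrices; see also Kaimanovich \cite{K00}. Brofferio and Schapira \cite{BS}
treated subgroups of $\GL(d,\Q)$, for which the real and $p$-adic flags have to
be taken together. These results rest on a discrete embedding into a locally
compact group of matrices. Such an embedding is not available for a linear
group with transcendental entries in general, for instance for $\SL(3,\Z[t])$.

A group with transcendental entries is an algebraic family of representations,
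and one can let this family degenerate. Dujardin and Favre \cite{DF} studied
degenerations in $\SL(2,\C)$. They constructed a stationary measure on the
projective line over $\C(\!(t)\!)$, and proved that it controls the blow-up of
the Lyapunov exponent. Our main result says that this measure, and its analogue
in any rank, is the whole Poisson boundary.

\medskip

Let $K$ be a field of characteristic zero, and endow $k=K(\!(t)\!)$ with the
absolute value $|f|=\exp(-\ord_t f)$. We call an algebraic group \emph{simple}
if it is connected and its Lie algebra is absolutely simple.

\begin{mthm}\label{Thm:main}
Let $\Gamma\le\SL(d,k)$ be a finitely generated group such that:
\begin{itemize}
\item[(B1)] the entries of its elements are algebraic over $K(t)$;
\item[(B2)] its Zariski closure is simple;
\item[(B3)] it is unbounded.
\end{itemize}
Then for every measure $\mu$ satisfying (A1) and (A2), the law $\nu$ of the
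Oseledets flag is the Poisson boundary of $(\Gamma,\mu)$.
\end{mthm}

The group $\Gamma$ may be very far from discrete. As an illustration take
$\Gamma=\SL(3,\Z[t,t^{-1}])$. The walk has an Oseledets flag at $t=0$, another
one at $t=\infty$, one for each value of $t$ in $\C^*$, and many $p$-adic ones.
By the theorem the first of them, a flag in $\Q(\!(t)\!)^3$, is already the
Poisson boundary. Each of the others is almost surely a function of it.

This is special to characteristic zero. Replace $\Z$ by $\mathbb F_p$, and give
almost all the mass to a fixed generating measure on $\SL(3,\mathbb F_p[t])$.
The exponents at $t=0$ are then small. So is the entropy of $\nu$, because the
residue field is finite, while non-amenability keeps the entropy of the walk
away from zero.

Any transcendental trace has a pole at some place. Theorem~\ref{Thm:main} is
therefore exactly complementary to the case of number fields, and we obtain:

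\begin{mthm}\label{Thm:linear}
Let $\Gamma\le\GL(d,\C)$ be a finitely generated group whose Zariski closure is
connected and reductive, and let $\mu$ satisfy (A1) and (A2). Then the Poisson
boundary of $(\Gamma,\mu)$ is the joint law of finitely many Oseledets flags.

More precisely, consider the adjoint action of $\Gamma$ on each simple ideal of
the Lie algebra. An ideal on which some trace is transcendental contributes one
flag, over a field of Laurent series. Any other ideal contributes one real flag
and finitely many $p$-adic flags.
\end{mthm}

Let us come back to the setting of \cite{DF}. Let $G$ be a finitely generated
group with a measure $\mathsf m$ satisfying (A1) and (A2). Let
$\rho_t\colon G\to\SL(2,\C)$ be a family of representations which is
holomorphic on the punctured disk and meromorphic at the origin. It defines a
representation $\rho_\na$ into $\SL(2,\C(\!(t)\!))$, which we assume to be
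non-elementary. Denote by $\nu_t$ and $\nu_\na$ the stationary measures, and by
$\chi(t)$ and $\chi_\na$ the Lyapunov exponents. Dujardin and Favre proved that
$\chi(t)\sim\chi_\na\log|t|^{-1}$. We determine the behavior of the two other
basic invariants of $\nu_t$, its entropy and its dimension.

\begin{mthm}\label{Thm:degeneration}
Assume that the entries of $\rho_\na$ are algebraic over $\C(t)$, and let $h>0$
be the entropy of the random walk on $\rho_\na(G)$. Then $\nu_\na$ is the
Poisson boundary of this walk. As $t\to0$, the Furstenberg entropy of $\nu_t$
and the entropy of the walk on $\rho_t(G)$ both tend to $h$, and
\[
\dim\nu_t\sim\frac{h}{2\chi_\na\log|t|^{-1}}.
\]
\end{mthm}

The representations $\rho_t$ need not be discrete or faithful, and no parameter
is excluded.

\medskip

Here is an outline of the proof of Theorem~\ref{Thm:main}. By the entropy
criterion, we must show that $H(R_n\mid\xi)=o(n)$. In the classical situation
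the flag locates $R_n$ up to a sublinear distance, and one counts the
remaining possibilities. In our case a ball may contain infinitely many elements
of $\Gamma$, so counting is useless. Instead we cut the problem in two at the
coset $R_nU_{\e n}$, where $U_j$ is the group of matrices congruent to $1$
modulo $t^j$.

We first prove that $\xi$ determines this coset up to an entropy $O(\e n)$, and
that once the coset is known, $\xi$ gives only $o(n)$ further information about
$R_n$. Then we prove that the coset determines $R_n$ up to an entropy $o(n)$.
If it did not, the remaining randomness of $R_n$ would modify many Taylor
coefficients of $\xi$ without being noticed. But such a modification is a
translation in a torsion-free group, and a distribution with a large atom is
never almost invariant under a translation.

Since $K$ is infinite, one difficulty remains. The entropy of $R_n$ might be
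concentrated on a sparse set of coefficients, at which $\nu$ happens to be very
spread out. To exclude this, we conjugate by an independent piece of the walk,
of random length. This moves the relevant coefficients to places where $\nu$
has large atoms, at no cost in information.

\diamant

The idea of turning hidden entropy into an increase of entropy at fine scales
is due to Hochman \cite{H}. It was applied to non-discrete subgroups of
$\SL(2,\mathbb R)$ by Hochman and Solomyak \cite{HS}, and of $\SL(2,\C)$ by
Rapaport and Ren \cite{RR}. Under a Diophantine condition, they show that the
stationary measure either carries all the entropy or has full dimension. For us
the second alternative does not exist, and an elementary lemma replaces
Hochman's inverse theorem. This is what makes every rank accessible.

For groups acting on non-proper hyperbolic spaces, the Poisson boundary was
identified by Maher and Tiozzo \cite{MT} and by Chawla, Forghani, Frisch and
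Tiozzo \cite{CFFT}, under a weak properness assumption on the action. For a
subgroup of $\SL(2,k)$ acting on its tree, this assumption forces
discreteness. Erschler and Frisch \cite{EF} study which linear groups have a
trivial boundary. For degenerating Schottky groups, the asymptotics of the
dimension of the limit set is due to Dang and Mehmeti \cite{DM}.

We leave the following questions open.
\begin{enumerate}
\item Can (B1) be removed? It is not assumed in \cite{DF}, and we use it only
in Lemma~\ref{lem:separation}. The analogous hypothesis for self-similar
measures on the line is removed in the recent preprint \cite{OA}.
\item In higher rank, is the single subspace $\xi_1$ already the Poisson
boundary?
\item What is the boundary when the Zariski closure is not reductive, or over
fields of positive characteristic and transcendence degree at least two?
\end{enumerate}

\diamant

Section~\ref{sec:prelim} contains preliminaries on entropy and on flags. In
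section~\ref{sec:products} we establish the facts on random products in
$\SL(d,k)$ that we need, since $k$ is not locally compact. The two halves of
the proof of Theorem~\ref{Thm:main} occupy sections~\ref{sec:coarse}
and~\ref{sec:fine}. Theorems~\ref{Thm:linear} and~\ref{Thm:degeneration} are
deduced in sections~\ref{sec:linear} and~\ref{sec:degeneration}.

\section{Entropy and flags}\label{sec:prelim}

\subsection{Entropy and boundaries}
Let $(\Omega,\prob)$ be the space of sequences $\omega=(g_n)_{n\ge1}$ of
increments, let $\sigma$ be the shift, and put $\omega_n=(g_1,\dots,g_n)$. We
say that a sequence of events holds \emph{with high probability} (w.h.p.) if
its probability tends to $1$. By (A2) the Shannon entropy $H(\mu)$ is finite.
The entropy of the walk is $h(\mu)=\lim\frac1nH(R_n)$.

For a discrete variable $X$ of finite entropy and arbitrary variables $Y,Z$, we
write $I(X;Y\mid Z)=H(X\mid Z)-H(X\mid Y,Z)$. If $W$ is discrete, the chain
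rule gives
\begin{align}
|I(X;Y\mid Z)-I(X;Y\mid Z,W)|&\le H(W\mid Z),\label{eq:I1}\\
I(X;Y\mid Z,W)&\le I(X;Y\mid Z)\quad\text{if $W$ is a function of $X$}.\label{eq:I2}
\end{align}

A \emph{boundary} is a measurable map $\xi$ from $\Omega$ to a standard Borel
$\Gamma$-space, such that $\xi(\omega)=g_1\xi(\sigma\omega)$ a.s. Its law $\nu$
is stationary, and its \emph{Furstenberg entropy} is
\begin{equation}\label{eq:furstenberg}
h(\nu)=I(g_1;\xi)=\sum_g\mu(g)\,D(g_*\nu\,\|\,\nu),
\end{equation}
where $D$ is the relative entropy. The variable $\xi^{(n)}=R_n^{-1}\xi$ has law
$\nu$ and is independent of $\omega_n$. It follows that
\begin{equation}\label{eq:additive}
H(\omega_n\mid\xi)=nH(g_1\mid\xi)\quad\text{and}\quad
I(R_n;\xi)=I(\omega_n;\xi)=nh(\nu).
\end{equation}
In particular $h(\mu)-h(\nu)=\lim\frac1nH(R_n\mid\xi)\ge0$.

\begin{thm}[Entropy criterion \cite{KV,K00}]\label{thm:criterion}
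If $H(\mu)<\infty$, a boundary is the Poisson boundary if and only if
$h(\nu)=h(\mu)$, that is, $H(R_n\mid\xi)=o(n)$.
\end{thm}

Events of small probability will be discarded by means of the following form of
Fano's inequality.

\begin{lem}\label{lem:fano}
For every $C$ there is a function $\theta$, with $\theta(\eta)\to0$ as
$\eta\to0$, having the following property. Let $X$ be a function of $n$ of the
increments, or a variable with at most $e^{Cn}$ values. If $Y$ coincides with a
function of $Y'$ on an event $E$ of probability at least $1-\eta$, then
\[
H(X\mid Y')\le H(X\mid Y)+\theta(\eta)\,n.
\]
\end{lem}

\begin{proof}
Conditioning on $\mathbf 1_E$ gives
$H(X\mid Y')\le H(\mathbf 1_E)+H(X\mid Y)+\prob(E^c)H(X\mid E^c)$. If $X$ has at
most $e^{Cn}$ values, the last term is at most $C\eta n$. In the other case
Gibbs' inequality bounds it by the sum of the $n$ terms
$\E[-\mathbf 1_{E^c}\log\mu(g_i)]$. These are uniformly small, because
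$-\log\mu(g_1)$ is integrable.
\end{proof}

\subsection{Norms}
In Theorem~\ref{Thm:main} we may replace $K$ by the subfield generated by the
coefficients of the entries of the generators and of their minimal polynomials.
So \emph{we assume that $K$ is countable}; then $k$ is separable.

Let $\cO=K[\![t]\!]$, and denote by $\alpha_0=\norm\cdot$ the sup norm on
$k^d$. Its isometry group is $U=\GL(d,\cO)$. For real $j>0$, the set
$U_j=\{u,\ \norm{u-1}\le e^{-j}\}$ is a normal subgroup of $U$.

The group $\GL(d,k)$ acts on norms by $g\alpha=\alpha\circ g^{-1}$, preserving
the distance $\dist(\alpha,\beta)=\sup_{v\ne0}|\log(\alpha(v)/\beta(v))|$. We
write $\norm u_\alpha$ for the operator norm, so that
$\dist(\alpha,u\alpha)=\log\max(\norm u_\alpha,\norm{u^{-1}}_\alpha)$. We shall
often use that
\begin{equation}\label{eq:compare}
\dist(g\alpha_0,\alpha)\le\Delta\quad\Longrightarrow\quad
e^{-2\Delta}\norm X_\alpha\le\norm{g^{-1}Xg}\le e^{2\Delta}\norm X_\alpha
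\end{equation}
for every matrix $X$.

\subsection{Cells in the flag variety}
Fix real numbers $\lambda_1>\dots>\lambda_s$ with $s\ge2$, and positive
integers $d_1,\dots,d_s$ with sum $d$. Put
$\gamma=\min_i(\lambda_i-\lambda_{i+1})$. Let $\cF$ be the space of flags
$0=\xi_0\subset\xi_1\subset\dots\subset\xi_s=k^d$ with
$\dim\xi_i/\xi_{i-1}=d_i$. The group $U$ acts transitively on $\cF$. We call
$[\xi]_j=U_j\xi$ the \emph{ball of level $j$} around $\xi$. These are the balls
of a complete separable ultrametric on $\cF$.

For $\xi\in\cF$ and $r\ge0$, define a norm by
\[
\alpha_{\xi,r}(v)=\max_i\Big(e^{-r\lambda_i}\inf_{w\in\xi_{i-1}}\norm{v-w}\Big).
\]
This is the ray from $\alpha_0$ towards $\xi$ in the space of norms. It is
Lipschitz in $r$, and $\alpha_{u\xi,r}=u\alpha_{\xi,r}$ for $u\in U$. For $r>0$
we write $\xi\sim_r\zeta$ if $\alpha_{\xi,r}=\alpha_{\zeta,r}$. The equivalence
classes are the \emph{cells of level $r$}.

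\begin{lem}\label{lem:cells}
Let $\xi,\zeta\in\cF$ and $r>0$.
\begin{enumerate}[(i)]
\item If $\norm{u-1}_{\alpha_{\xi,r}}<1$, then $u\xi\sim_r\xi$. In particular
cells are open and closed.
\item If $\zeta\sim_r\xi$, then $\zeta=u\xi$ for some $u$ such that
$\norm{u-1}_{\alpha_{\xi,r'}}\le e^{-\gamma(r-r')}$ for all $0\le r'\le r$. In
particular $\zeta\in[\xi]_{\gamma r}$, and $\zeta\sim_{r'}\xi$ for $0<r'\le r$.
\item If $\dist(\alpha_{\xi,r},\alpha_{\zeta,r})\le\gamma w$ with $0\le w<r$,
then $\zeta\sim_{r-w}\xi$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\xi$ is the standard flag. Write $\norm\cdot_r$ for the
operator norm relative to $\alpha_{\xi,r}$. In block notation,
\[
\norm u_r=\max_{i,j}e^{r(\lambda_j-\lambda_i)}\norm{u_{ij}},
\]
and $\lambda_j-\lambda_i\ge\gamma$ for the blocks below the diagonal.

In (i), $u$ lies in the group $\{\norm{u-1}_r<1\}$. In (ii), $\zeta=u\xi$ for
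some $u$ in the group $\{u\in U,\ \norm{u^{\pm1}}_r\le1\}$, whose elements are
block upper triangular modulo $t$. In both groups the diagonal blocks are
invertible over $\cO$, so block Gaussian elimination can be carried out inside
the group. It gives $u\xi=(1+Y)\xi$, where $Y$ is strictly block lower
triangular and $\norm Y_r\le1$. Then $\norm Y_{r'}\le e^{-\gamma(r-r')}$ for
$0\le r'\le r$. So $1+Y$ preserves both $\alpha_0$ and $\alpha_{\xi,r'}$, which
proves (i) and (ii).

In (iii), write $\zeta=u\xi$ with $u\in U$. Then
$\norm{u^{\pm1}}_r\le e^{\gamma w}$ and $\norm{u^{\pm1}}_0\le1$. The formula
above yields $\norm{u^{\pm1}}_{r-w}\le1$.
\end{proof}

\section{Random products of matrices in $\SL(d,k)$}\label{sec:products}

Over local fields, the results of \S\ref{subs:oseledets} and
\S\ref{subs:positivity} are classical. For $d=2$ positivity is proved in
\cite[\S3]{DF}. We include short proofs in our setting, modeled on the
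arguments of Raghunathan \cite{R} and Furstenberg \cite{F63}.
Proposition~\ref{prop:oseledets} can also be deduced from \cite{KM}.

\subsection{The Oseledets flag}\label{subs:oseledets}
Write $R_n=u_na_nu_n'$ with $u_n,u_n'\in U$ and $a_n$ diagonal, with entries of
non-increasing absolute value. By Kingman's theorem applied to exterior powers,
the numbers $\frac1n\log|(a_n)_{pp}|$ converge a.s. to constants. Let
$\lambda_1>\dots>\lambda_s$ be their distinct values and $d_1,\dots,d_s$ their
multiplicities. When $s\ge2$ we use the above notation for these data, and we
set
\[
\Delta_n(g,\zeta)=\dist(g\alpha_0,\alpha_{g\zeta,n})\qquad(g\in\Gamma,\ \zeta\in\cF).
\]

\begin{prop}\label{prop:oseledets}
Suppose $s\ge2$. Then \eqref{eq:flag} defines a boundary
$\xi\colon\Omega\to\cF$, and a.s.
\[
\Delta_n:=\Delta_n(R_n,\xi^{(n)})=\dist(R_n\alpha_0,\alpha_{\xi,n})=o(n).
\]
\end{prop}

\begin{proof}
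Let $\zeta_n$ be the image of the standard flag under $u_n$, so that
$\dist(R_n\alpha_0,\alpha_{\zeta_n,n})=o(n)$. By (A2) and the Borel--Cantelli
lemma, $\dist(R_n\alpha_0,R_{n+1}\alpha_0)=o(n)$. Given $\e>0$,
Lemma~\ref{lem:cells}(iii) shows that $\zeta_{n+1}\sim_{(1-\e)n}\zeta_n$ for
large $n$. Cells are nested and closed, and their diameters tend to $0$. Thus
$\zeta_n$ converges to a flag $\xi$, with $\xi\sim_{(1-\e)n}\zeta_n$ for large
$n$. This gives $\dist(R_n\alpha_0,\alpha_{\xi,n})=o(n)$.

Consequently $\frac1n\log\norm{R_n^{-1}v}\to-\lambda_i$ for
$v\in\xi_i\setminus\xi_{i-1}$. So $\xi$ is given by \eqref{eq:flag}, and
$\xi(\omega)=g_1\xi(\sigma\omega)$.
\end{proof}

\subsection{Positivity}\label{subs:positivity}
Until the end of section~\ref{sec:fine} we assume (B1)--(B3), and denote by
$\bG$ the Zariski closure of $\Gamma$. Representations of $\bG$ are algebraic,
defined over $k$, and endowed with the sup norm in some basis. They are
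completely reducible and have determinant $1$. A non-trivial representation
$\pi$ has finite kernel, hence is a finite morphism. The entries of $g$ then
satisfy monic equations whose coefficients are polynomial in $\pi(g)$, so
$\pi(\Gamma)$ is unbounded.

Points of a projective space $\PP(V)$ are represented by unit vectors. A measure
on $\PP(V)$ is \emph{proper} if it gives no mass to any proper subspace.

\begin{lem}\label{lem:proper}
Let $W$ be a representation of $\bG$ and $\vartheta$ a stationary probability
measure on $\PP(W)$. There is a subrepresentation $V$ such that the restriction
of $\vartheta$ to $\PP(V)$ is non-zero and proper.
\end{lem}

\begin{proof}
Consider the subspaces of positive mass whose dimension is minimal. Their
pairwise intersections are null, so finitely many of them have maximal mass. By
stationarity and (A1), $\Gamma$ permutes the latter. Each of them is preserved
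by a finite index subgroup, which is Zariski dense since $\bG$ is connected.
\end{proof}

\begin{prop}\label{prop:positive}
In every non-trivial representation of $\bG$, the top Lyapunov exponent is
positive.
\end{prop}

\begin{proof}
It is enough to treat an irreducible representation $W$.

\step1{There is a stationary measure on a Grassmannian of $W$.}

Consider the ultrametric seminorms on $W$ whose maximum on a fixed basis is
$1$. They form a compact metrizable space for pointwise convergence, on which
$\Gamma$ acts continuously after rescaling. Pick a stationary probability
measure on it.

The balls of a norm form a chain of $\cO$-lattices, which falls into finitely
many homothety classes. There are only countably many lattices. So if norms had
positive mass, we would get a finite stationary measure on the countable set of
finite sets of classes. Its atoms of maximal mass would form a finite invariant
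set. A finite index subgroup of $\Gamma$ would then fix a class, and hence a
lattice because determinants equal $1$. This contradicts unboundedness.

Thus almost every seminorm has a non-trivial kernel, and taking kernels gives a
stationary measure on the $r$-planes of $W$, for some $0<r<\dim W$.
Lemma~\ref{lem:proper} provides a subrepresentation $V\subset\bigwedge^rW$ and a
proper stationary probability measure $\vartheta$ on $\PP(V)$. It is
non-trivial, because $W$ is irreducible. It suffices to prove positivity in
$V$, where we now work.

\step2{There is $c>0$ such that for every $A\in\End(V)$,}
\begin{equation}\label{eq:nocancel}
\prob\big(\norm{AR_n}\ge c\norm A\norm{R_n}\text{ for all }n\ge0\big)\ge3/4 .
\end{equation}
Let $D=\dim V$. For a linear form $\phi$ of norm $1$, put
$N_\phi=\{x,\ |\phi(x)|\le\e\}$. We have
$\vartheta(N_\phi)^D\le\vartheta^{\otimes D}(|\det|\le\e)$. By properness we
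can fix $\e$ so that $\vartheta(N_\phi)\le1/8$ for all $\phi$.

If $\norm{\phi R_n}<\e^2\norm{R_n}$, then $R_n$ maps into $N_\phi$ every $x$
such that $\norm{R_nx}>\e\norm{R_n}$. These points have mass at least $7/8$.
But $(R_n)_*\vartheta(N_\phi)$ is a martingale of mean at most $1/8$, so by
Doob's inequality it reaches $7/8$ with probability at most $1/4$. Taking for
$\phi$ a normalized row of $A$ of maximal norm, we get \eqref{eq:nocancel} with
$c=\e^2$.

\step3{Conclusion.}

The semigroup generated by $\supp(\mu)$ is unbounded. Otherwise its elements
would map a common lattice into itself, hence onto itself. Every element of
this semigroup a.s. occurs as some $R_p^{-1}R_q$, so $\sup_n\norm{R_n}=\infty$
a.s. Apply \eqref{eq:nocancel} at the first time when $\norm{R_n}\ge e/c^2$.
This gives $n_0$ such that, with probability at least $1/2$, we have
$\norm{R_n}\ge e/c$ for all $n\ge n_0$. Hence for each $A$, with probability at
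least $1/4$, $\norm{AR_n}\ge e\norm A$ for all $n\ge n_0$.

Let $E_j$ be the event that $\norm{R_{jn_0+n}}\ge e\norm{R_{jn_0}}$ for all
$n\ge n_0$. Then $\prob(E_j)\ge1/4$, and
$\log\norm{R_{pn_0}}\ge\sum_{j<p}\mathbf 1_{E_j}$. So the top exponent is at
least $1/(4n_0)$.
\end{proof}

\subsection{A reduction}\label{subs:reduction}

\begin{lem}\label{lem:separation}
For every representation $\pi$ of $\bG$ there is $C$ such that
$\norm{\pi(g)-1}\ge e^{-C|g|}$ whenever $g\in\Gamma$ and $\pi(g)\ne1$.
\end{lem}

\begin{proof}
By (B1), $\bG$ is defined over the algebraic closure of $K(t)$. So are its
representations, up to conjugacy over a finite extension of $k$, since $\bG$ is
semisimple. Conjugacy changes norms by a bounded factor. We may thus assume
that the entries of $\pi(\Gamma)$ are rational functions on a projective curve
over $K$, and that the absolute value is given by a point of this curve. A
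non-zero entry of $\pi(g)-1$ has $O(|g|)$ poles, counted with multiplicity.
Hence it vanishes to order $O(|g|)$.
\end{proof}

By Proposition~\ref{prop:positive} we have $s\ge2$, so
Proposition~\ref{prop:oseledets} applies. We claim that in proving
Theorem~\ref{Thm:main} we may replace (B1) by the two following properties:
\begin{itemize}
\item[(C1)] $\xi_1$ is a line, and its law $\nu_1$ on $\PP(k^d)$ is proper;
\item[(C2)] $\norm{g-1}\ge e^{-C|g|}$ for all $g\in\Gamma\setminus\{1\}$.
\end{itemize}
Indeed, Proposition~\ref{prop:oseledets} shows that $R_n=ua'_nb_n$, where
$u\in U$ depends only on $\xi$, the matrix $a'_n$ is diagonal with entries
$t^{-\lfloor n\lambda_i\rfloor}$, and $\log\norm{b_n^{\pm1}}=o(n)$. Thus the
Oseledets flag of any subrepresentation of $\bigwedge^{d_1}k^d$ is a function of
$\xi$. Moreover the top exponent of $\bigwedge^{d_1}k^d$ is simple, with
Oseledets line $\bigwedge^{d_1}\xi_1$.

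Apply Lemma~\ref{lem:proper} to the law of this line. By ergodicity of the
shift, the line lies a.s. in the resulting subspace $V$. So $V$ is a
non-trivial representation, and the image of $\Gamma$ in $\SL(V)$ satisfies
(B2), (B3), (C1) and (C2). As the kernel is finite, the estimate
$H(R_n\mid\xi)=o(n)$ for this image implies the same estimate for $\Gamma$.

\medskip

\emph{In sections~\ref{sec:coarse} and~\ref{sec:fine} we assume (B2), (B3),
(C1) and (C2).} Put $m=d+1$. We say that $m$ lines $x^1,\dots,x^m$ are
\emph{$\beta$-spread} if for every matrix $X$,
\begin{equation}\label{eq:spread}
\inf_{c\in k}\norm{X-c}\le e^\beta\max_l\norm{Xx^l\wedge x^l}.
\end{equation}
By (C1), $m$ independent lines of law $\nu_1$ a.s. form a projective frame.
Both sides of \eqref{eq:spread} are then norms on matrices modulo scalars.
Therefore these lines are $\beta$-spread with a probability which tends to $1$
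as $\beta\to\infty$. Note that when $X$ has trace zero the left hand side of
\eqref{eq:spread} equals $\norm X$, because $|d|=1$.

\section{Entropy at coarse scales}\label{sec:coarse}

We now compare the information contained in $\xi$ with that contained in the
coset $R_nU_{\e n}$.

\subsection{The stationary measure has finite dimension}

\begin{lem}\label{lem:finite}
There is $A\ge1$ with the following property. For $r\ge1$ there exist a union
$\mathcal C_r$ of at most $e^{Ar}$ cells of level $r$, and a union
$\mathcal B_r$ of at most $e^{Ar}$ balls of level $r$, such that
$\nu(\mathcal C_r)\to1$ and $\nu(\mathcal B_r)\to1$ as $r\to\infty$.
\end{lem}

\begin{proof}
Let $n=\lceil2r\rceil$. W.h.p. we have $|R_n|\le Cn$ and
$\Delta_n\le\gamma n/4$. On this event $R_n$ takes at most $e^{Ar}$ values, and
by Lemma~\ref{lem:cells}(iii) it determines the cell of level $r$ containing
$\xi$. This defines $\mathcal C_r$. A cell of level $r/\gamma$ lies in a ball
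of level $r$, so we get $\mathcal B_r$ by increasing $A$.
\end{proof}

To work with finitely many values, we truncate. Let $B_r(\zeta)$ be the ball
$[\zeta]_r$ if $\zeta\in\mathcal B_r$, and a symbol $*$ otherwise. Given a
\emph{truncation level} $r_0$ and $r\le r_0$, let $P_r(\zeta)$ be the cell of
level $r$ containing $\zeta$ if $\zeta\in\mathcal C_{r_0}$, and $*$ otherwise.

\subsection{The flag adds little to the coset}

\begin{prop}\label{prop:cost}
For every $\e>0$ we have $I(\omega_n;\xi\mid R_nU_{\e n})=o(n)$.
\end{prop}

\begin{proof}
Let $P=P_n(\xi)$, with truncation level $n$, and $Z=R_nU_{\e n}$. By
\eqref{eq:I1} and \eqref{eq:I2},
\[
I(\omega_n;\xi\mid Z)\le I(\omega_n;\xi\mid Z,P)+H(P\mid Z)
\le I(\omega_n;\xi\mid P)+H(P\mid Z).
\]

\step1{$I(\omega_n;\xi\mid P)=o(n)$.}

This is a version of an argument of Ledrappier \cite{L83}. Fix $j\ge1$ and
$\eta>0$. W.h.p. we have $P\ne*$ and $\max_{i\le n}\Delta_i\le\gamma\eta n/4$.
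On this event, let $\zeta$ be any flag in $P$ and write $\zeta=u\xi$ as in
Lemma~\ref{lem:cells}(ii). By \eqref{eq:compare}, for $i\le(1-\eta)n$ and large
$n$,
\[
\norm{R_i^{-1}uR_i-1}\le e^{2\Delta_i-\gamma(n-i)}\le e^{-j}.
\]
So the ball $[\xi^{(i)}]_j=[R_i^{-1}\zeta]_j$ is a function of $(P,\omega_i)$.
Lemma~\ref{lem:fano}, applied to the single increment $g_{i+1}$, gives
\[
H(g_{i+1}\mid P,\omega_i)\le H(g_{i+1}\mid[\xi^{(i)}]_j)+o(1)=H(g_1\mid[\xi]_j)+o(1),
\]
uniformly in $i\le(1-\eta)n$. Summing over $i$, we get
\[
\limsup_{n\to\infty}\frac1nH(\omega_n\mid P)\le H(g_1\mid[\xi]_j)+\eta H(\mu).
\]
The right hand side tends to $H(g_1\mid\xi)$ as $j\to\infty$ and $\eta\to0$. We
conclude by \eqref{eq:additive}, since
$I(\omega_n;\xi\mid P)=H(\omega_n\mid P)-H(\omega_n\mid\xi)$.

\step2{$H(P\mid Z)=o(n)$.}

Let $0<\eta\le\e$. An element of $Z$ applied to an element of
$[\xi^{(n)}]_{\eta n}$ gives a flag $R_nuR_n^{-1}\xi$ with $u\in U_{\eta n}$.
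If $2\Delta_n<\eta n$, then by \eqref{eq:compare} and Lemma~\ref{lem:cells}(i)
this flag lies in the same cell of level $n$ as $\xi$. So w.h.p. $P$ is a
function of $Z$ and $B_{\eta n}(\xi^{(n)})$. By Lemma~\ref{lem:fano},
$H(P\mid Z)\le A\eta n+o(n)$, and $\eta$ is arbitrary.
\end{proof}

\subsection{The flag almost determines the coset}

\begin{prop}\label{prop:coarse}
There is $C$ such that for every small $\e>0$,
\[
\liminf_{n\to\infty}\frac1nH(R_nU_{\e n}\mid\xi)\le C\e.
\]
\end{prop}

\begin{proof}
Let $n_0$ be a large integer, $w=\lceil4\e n_0/\gamma\rceil$ and $J=\gamma w$.
Since $\e$ is small, $w\le n_0/4$. We use the truncation level $3n_0$. The
variables $P_r(\xi)$ get finer as $r$ increases, and their entropy is at most
$4An_0$. By the pigeonhole principle there is an integer $n\in[n_0,2n_0]$ such
that
\begin{equation}\label{eq:pigeon}
H\big(P_{n+w}(\xi)\mid P_{n-w}(\xi)\big)\le8Aw.
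\end{equation}

We will recover the coset from the action of $R_n$ on $m$ auxiliary flags. Let
$\zeta^1,\dots,\zeta^m$ be independent flags of law $\nu$, independent of
$\omega$. Each pair $(R_n,R_n\zeta^l)$ has the law of $(R_n,\xi)$. Put
\[
Y=\big(P_{n+w}(R_n\zeta^l),\,B_J(\zeta^l)\big)_{1\le l\le m}.
\]
Let $E$ be the event that:
\begin{itemize}
\item no component of $Y$ equals $*$;
\item $\Delta_n$ and all the $\Delta_n(R_n,\zeta^l)$ are at most $J/16$;
\item the lines $\zeta^1_1,\dots,\zeta^m_1$ are $(J/4)$-spread.
\end{itemize}
Then $\prob(E)\to1$ as $n_0\to\infty$. On $E$ we have
$R_n\zeta^l\sim_{n-w}\xi$ by Lemma~\ref{lem:cells}(iii). Hence
\eqref{eq:pigeon} and Lemma~\ref{lem:fano} give
\begin{equation}\label{eq:Y}
H(Y\mid\xi)\le m(8Aw+AJ)+o(n).
\end{equation}

We claim that on $E$, the variable $Y$ leaves at most $d$ possibilities for
$R_nU_{\e n}$. Consider two outcomes $(R,(\zeta^l))$ and
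$(\tilde R,(\tilde\zeta^l))$ in $E$ with the same value of $Y$, and put
$u=R^{-1}\tilde R$. Both $R\alpha_0$ and $\tilde R\alpha_0$ are within $J/16$
of $\alpha_{R\zeta^1,n}$, so $\norm u\le e^{J/8}$.

Fix $l$. By Lemma~\ref{lem:cells}(ii) and \eqref{eq:compare},
$u\tilde\zeta^l=v'\zeta^l$ with $v'\in U_{7J/8}$. Also
$\tilde\zeta^l=v\zeta^l$ with $v\in U_J$. For a unit vector $x\in\zeta^l_1$ we
thus have $uvx=c\,v'x$, where $|c|\le e^{J/8}$. Therefore
\[
\norm{ux\wedge x}=\norm{u(1-v)x\wedge x+c\,(v'-1)x\wedge x}\le e^{-3J/4}.
\]
By \eqref{eq:spread}, $u$ is within $e^{-J/2}\le e^{-\e n}$ of a scalar. Since
$\det u=1$, this scalar can be taken to be a $d$-th root of unity. The claim
follows.

Using Lemma~\ref{lem:fano} once more, we get
$H(R_nU_{\e n}\mid Y)\le\log d+o(n)$. Together with \eqref{eq:Y}, this proves
the proposition.
\end{proof}

\section{Entropy at fine scales}\label{sec:fine}

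The purpose of this section is to prove the following result, and to deduce
Theorem~\ref{Thm:main}.

\begin{prop}\label{prop:fine}
For every $\e>0$ we have $H(R_n\mid R_nU_{\e n})=o(n)$.
\end{prop}

\subsection{Translations in a torsion-free group}
The next lemma is in the spirit of the sumset inequalities for entropy
\cite{T}. It matters that the estimate is linear, so that it can be averaged.

\begin{lem}\label{lem:torsion}
For all $\delta,\kappa>0$ there is a constant $C(\delta,\kappa)$ with the
following property. Let $X$ and $T$ be independent random variables in a
countable torsion-free abelian group. Assume that $H(X)<\infty$, and that $T$
has an atom of mass at least $\kappa$. Then
\[
H(X)\le\delta+C(\delta,\kappa)\,I(X;X+T).
\]
\end{lem}

\begin{proof}
Write $I=I(X;X+T)$. Let $\tau$ be the atom of $T$, let $x_0$ be a most likely
value of $X$, and put $p=\prob(X\ne x_0)$.

For $y\ne0$ the points $\tau+iy$ ($i\ge0$) are distinct, so their masses go from
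at least $\kappa$ to $0$. Hence two distinct translates of the law of $T$ are
at $\ell^1$ distance at least $\kappa$. Let $Q_x$ be the law of $x+T$ and $Q$
that of $X+T$. An independent copy $X'$ of $X$ differs from $X$ with
probability at least $p$. By Pinsker's inequality,
\begin{equation}\label{eq:pinsker}
p\kappa^2\le\E\norm{Q_X-Q_{X'}}_1^2\le4\,\E\norm{Q_X-Q}_1^2\le8I.
\end{equation}

Next let $X_1$ be $X$ conditioned on $X\ne x_0$. By \eqref{eq:I2},
$I\ge p\,I(X_1;X_1+T)$. By \eqref{eq:I1} with $W=\mathbf 1_{T=\tau}$, we have
$I(X_1;X_1+T)\ge\kappa H(X_1)-\log2$. Therefore
\[
H(X)=H(\mathbf 1_{X\ne x_0})+pH(X_1)\le H(\mathbf 1_{X\ne x_0})+(I+p\log2)/\kappa .
\]
Finally $H(\mathbf 1_{X\ne x_0})\le\delta+C_\delta\,p$, and we conclude by
\eqref{eq:pinsker}.
\end{proof}

\subsection{Linearization}\label{subs:linear}
Let $\fg\subset\mathfrak{sl}(d,k)$ be the Lie algebra of $\bG$. Since $K$ has
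characteristic zero, the exponential is a bijection from $t^jM_d(\cO)$ onto
$U_j$ for every integer $j\ge1$. If $u\in\bG(k)\cap U_1$, then $\log u\in\fg$.
Indeed, let $F$ be a polynomial vanishing on $\bG$. Each coefficient of the
Laurent series $F(\exp(z\log u))$ is a polynomial in $z$ which vanishes on
$\Z$, hence is zero. It remains to differentiate at $z=0$.

The semigroup generated by $\supp(\mu)$ is Zariski dense in $\bG$. By
Burnside's theorem it contains a finite set $\Phi$ such that the maps
$\Ad(f^{-1})$, $f\in\Phi$, span $\End(\fg)$. For $g\in\Gamma$ define the
non-negative integer
\[
S(g)=\max_{f\in\Phi}\log\norm{\Ad(fg)^{-1}}.
\]
There is $\beta_0$ such that for all $g\in\Gamma$ and $X\in\fg$,
\begin{equation}\label{eq:burnside}
\max_{f\in\Phi}\norm{t^{S(g)}\Ad(fg)^{-1}X}\ge e^{-\beta_0}\norm X .
\end{equation}
To see this, suppose $\norm X=1$. Some endomorphism of norm $1$ sends $X$ to a
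unit vector realizing the norm of $\Ad(g^{-1})$. This endomorphism is a linear
combination of the $\Ad(f^{-1})$ with bounded coefficients, and
$S(g)=\log\norm{\Ad(g^{-1})}+O(1)$.

Conjugating by $fg$ will move the scales by $S(g)$. The next lemma says that
many different shifts occur.

\begin{lem}\label{lem:range}
There is $c_1>0$ such that, w.h.p. as $L\to\infty$, the sequence
$S(R_1),\dots,S(R_L)$ takes at least $c_1L$ distinct values.
\end{lem}

\begin{proof}
By Proposition~\ref{prop:positive} and $\det\Ad=1$, the ratio $S(R_\ell)/\ell$
converges a.s. to some $\Lambda>0$. Moreover
$|S(R_\ell)-S(R_{\ell-1})|\le C|g_\ell|$. Choose $M$ such that
$\E[C|g_1|\mathbf 1_{C|g_1|>M}]\le\Lambda/4$. Up to time $L$, the running
maximum of the sequence increases by $(\Lambda+o(1))L$. The times when
$C|g_\ell|>M$ account for at most $(\Lambda/4+o(1))L$. So w.h.p. the running
maximum increases at least $\Lambda L/(2M)$ times.
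\end{proof}

Fix $\beta$ such that $m$ independent lines of law $\nu_1$ are $\beta$-spread
with probability at least $3/4$, and fix a positive integer $b>\beta+\beta_0$.
For a line $x$ we write $[x]_q=U_qx$, as for flags.

\subsection{Proof of Proposition~\ref{prop:fine}}
Put $a=\lceil\e n\rceil$ and $Z_j=R_nU_j$. W.h.p. $|R_n|\le Cn$. By (C2), on
this event $Z_N$ determines $R_n$, where $N=C'n$ and $C'>\e$ is a large
integer. In view of Lemma~\ref{lem:fano}, it is enough to show that
\begin{equation}\label{eq:goal}
\sum_{j=a}^{N-1}H_j=o(n),\qquad\text{where }H_j=H(Z_{j+1}\mid Z_j).
\end{equation}

Let $x$ be a line of law $\nu_1$, independent of $R_n$. For $w\in\Gamma$ put
\[
J(w)=I(R_n;R_nwx\mid Z_a).
\]
We will show that $J(fg)$ is small for a random $g$, and that it dominates a
definite proportion of the sum in \eqref{eq:goal}.

Each $f\in\Phi$ is charged by some convolution power $\mu^{l(f)}$. Let
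$L=\lfloor c_2n\rfloor$ and $L'=L+\max_fl(f)$. By (A2), we can fix
$0<c_2<1/2$ so small that w.h.p.
\begin{equation}\label{eq:short}
\max_{\ell\le L}S(R_\ell)\le a/2\quad\text{and}\quad
\norm{R_{L'}}\norm{R_{L'}^{-1}}\le e^{a/2}.
\end{equation}

\step1{For $f\in\Phi$ we have $\int J(fg)\,d\mu^\ell(g)=o(n)$, uniformly in
$\ell\le L$.}

Let $n'=n+L'$ and $W=(Z_a,g_{n+1},\dots,g_{n'})$. By the second estimate in
\eqref{eq:short}, applied to $g_{n+1}\cdots g_{n'}$, the variable $W$
determines w.h.p. the coset $Z'=R_{n'}U_{\e n'/4}$. Using \eqref{eq:I1},
\eqref{eq:I2}, Lemma~\ref{lem:fano} and Proposition~\ref{prop:cost}, we get
\[
I(R_n;\xi\mid W)\le I(\omega_{n'};\xi\mid W)
\le I(\omega_{n'};\xi\mid Z')+H(Z'\mid W)=o(n).
\]
For $p\le L'$ put $w_p=g_{n+1}\cdots g_{n+p}$. We have
$\xi_1=R_nw_p\xi_1^{(n+p)}$, and the three factors are independent. Thus
\[
\int J\,d\mu^p=I(R_n;\xi_1,w_p\mid Z_a)
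\le I(R_n;\xi,g_{n+1},\dots,g_{n'}\mid Z_a)=I(R_n;\xi\mid W)=o(n).
\]
It remains to note that
$\mu^{l(f)+\ell}\ge\mu^{l(f)}(f)\,\delta_f*\mu^\ell$.

\step2{At most scales, $\nu_1$ has large atoms.}

Let $0<\kappa<1$. Say that a line $y$ is \emph{$q$-heavy} if
$\nu_1([y]_{q+b})\ge\kappa\,\nu_1([y]_q)$. Call an integer $q\in[1,N]$
\emph{regular} if the $q$-heavy lines have mass at least $1-1/(4m)$.

By Lemma~\ref{lem:finite}, the set $\Sigma$ of lines $y$ such that
$\nu_1([y]_{N+b})\ge e^{-2AN}$ has mass tending to $1$. For $y\in\Sigma$,
\[
\sum_{q=1}^N\log\frac{\nu_1([y]_q)}{\nu_1([y]_{q+b})}\le2AbN,
\]
so $y$ fails to be $q$-heavy for at most $2AbN/\log(1/\kappa)$ values of $q$.
If $n$ is large and $q$ is irregular, the lines of $\Sigma$ which are not
$q$-heavy have mass at least $1/(8m)$. Hence there are at most
$16mAbN/\log(1/\kappa)$ irregular integers. Since $N/L$ is bounded, we can fix
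$\kappa$, independent of $n$, so that \emph{at most $c_1L/2$ integers are
irregular}.

\step3{At regular scales, entropy produces information.}

Fix $\delta>0$ and $g\in\Gamma$ such that $S=S(g)\le a/2$. We claim that for
large $n$,
\begin{equation}\label{eq:gain}
\sum_{\substack{a\le j<N\\ j-S\text{ regular}}}H_j
\le2m|\Phi|\,\delta N+2mb\,C(\delta,\kappa)\sum_{f\in\Phi}J(fg).
\end{equation}

For each $j$, choose a representative $r_j\in\Gamma$ of the coset $Z_j$, as a
function of this coset. By \S\ref{subs:linear},
\[
R_n=r_j\exp(t^jX_j)\quad\text{with }X_j\in\fg,\ \norm{X_j}\le1.
\]
Given $Z_j$, the reduction of $X_j$ modulo $t$ determines $Z_{j+1}$.

Fix $f\in\Phi$, and put $w=fg$ and $v=w^{-1}r_a^{-1}R_nw$. For $a\le j<N$ and
$q=j-S$, we have
\begin{equation}\label{eq:v}
v=v_j\exp(t^qY),\qquad Y=t^S\Ad(w^{-1})X_j,\qquad\norm Y\le1.
\end{equation}
Here $v_j=w^{-1}r_a^{-1}r_jw$ is a function of $Z_j$. It lies in $U_{a-S}$, as
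one sees by taking the logarithm of $r_a^{-1}r_j\in U_a$. Also $q\ge a/2\ge b$.

Given $Z_a$, knowing $vx$ is the same as knowing $R_nwx$. So the sequence
$I^f_q=I(R_n;[vx]_q\mid Z_a)$ is non-decreasing and bounded by $J(w)$. It
follows that
\begin{equation}\label{eq:telescope}
\sum_{q\ge1}\big(I^f_{q+b}-I^f_q\big)\le b\,J(fg).
\end{equation}
By the chain rule, \eqref{eq:I2} and \eqref{eq:v},
\begin{align*}
I^f_{q+b}-I^f_q&=I\big(R_n;[vx]_{q+b}\mid Z_a,[vx]_q\big)\\
&\ge I\big(R_n;[vx]_{q+b}\mid Z_j,[vx]_q\big)
=I\big(R_n;[\exp(t^qY)x]_{q+b}\mid Z_j,[x]_q\big).
\end{align*}

Let us compute the last quantity. Represent $x$ by the vector in $\cO^d$ whose
first coordinate of absolute value $1$, say $x_i$, equals $1$. The line
$\exp(t^qY)x$ is then represented by
\[
x+t^q\big(Yx-(Yx)_i\,x\big)\pmod{t^{q+b}}.
\]
In the torsion-free group $(\cO/t^b\cO)^d$, let $T$ be the vector formed by the
Taylor coefficients of $x$ of orders $q,\dots,q+b-1$, and let
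\[
\psi_{f,x}=Yx-(Yx)_i\,x\pmod{t^b}.
\]
The latter depends on $x$ only through $[x]_q$. So, given $Z_j$ and $[x]_q$, it
is a function of $R_n$ and it is independent of $T$. Moreover the ball
$[\exp(t^qY)x]_{q+b}$ carries the same information as $\psi_{f,x}+T$.

Denote by $\iota_f(z,y)$ the mutual information of $\psi_{f,x}$ and
$\psi_{f,x}+T$, conditioned on $Z_j=z$ and $[x]_q=[y]_q$. We have shown that
\begin{equation}\label{eq:local}
I^f_{q+b}-I^f_q\ge\E\,\iota_f(Z_j,x).
\end{equation}

Suppose now that $q$ is regular, and fix $z$. Let $y^1,\dots,y^m$ be lines
which are $\beta$-spread and $q$-heavy. Given $Z_j=z$, the family
$(\psi_{f,y^l})_{f\in\Phi,\,l\le m}$ determines $Z_{j+1}$. Indeed, suppose two
values of $X_j$ give the same family, and let $X$ be their difference. Since
$\norm{Yy-(Yy)_i\,y}=\norm{Yy\wedge y}$ in our normalization,
\eqref{eq:spread} and \eqref{eq:burnside} imply that
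$\norm X\le e^{\beta_0+\beta-b}<1$.

On the other hand, conditioned on $[x]_q=[y^l]_q$, the variable $T$ has an atom
of mass at least $\kappa$. By Lemma~\ref{lem:torsion},
\[
H(Z_{j+1}\mid Z_j=z)\le\sum_{f,l}H(\psi_{f,y^l}\mid Z_j=z)
\le\sum_{f,l}\big(\delta+C(\delta,\kappa)\,\iota_f(z,y^l)\big).
\]
If the $y^l$ are independent with law $\nu_1$, this inequality holds with
probability at least $1/2$, and its right hand side is always non-negative.
Integrating over the $y^l$ and over $z$, and using \eqref{eq:local}, we obtain
\[
\tfrac12H_j\le m|\Phi|\,\delta+m\,C(\delta,\kappa)\sum_{f\in\Phi}\big(I^f_{q+b}-I^f_q\big).
\]
Summing over $j$ and using \eqref{eq:telescope} gives \eqref{eq:gain}.

\step4{Averaging over the shifts.}

Let $g$ be random, with law $\frac1L\sum_{\ell=1}^L\mu^\ell$. By
Lemma~\ref{lem:range} and \eqref{eq:short}, w.h.p. the sequence
$(S(R_\ell))_{\ell\le L}$ stays below $a/2$ and takes at least $c_1L$ values.
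For any $j\in[a,N)$, Step 2 shows that $j-S(R_\ell)$ is then regular for at
least $c_1L/2$ indices $\ell$. So for large $n$ and every such $j$,
\[
\prob\big(S(g)\le a/2\text{ and }j-S(g)\text{ is regular}\big)\ge c_1/4.
\]
Integrating \eqref{eq:gain} over $\{S(g)\le a/2\}$ and using Step 1, we get
\[
\frac{c_1}4\sum_{j=a}^{N-1}H_j\le2m|\Phi|\,\delta N+o(n).
\]
The constants $c_1$ and $N/n$ do not depend on $\delta$, which is arbitrary.
This proves \eqref{eq:goal}, and the proposition.\qed

\subsection{Proof of Theorem~\ref{Thm:main}}
By \S\ref{subs:reduction} we may assume (C1) and (C2). For every small $\e>0$,
\[
H(R_n\mid\xi)\le H(R_nU_{\e n}\mid\xi)+H(R_n\mid R_nU_{\e n}).
\]
Propositions~\ref{prop:coarse} and~\ref{prop:fine} show that the limit of
$\frac1nH(R_n\mid\xi)$ is at most $C\e$. Hence it is zero, and
Theorem~\ref{thm:criterion} applies.\qed

\section{Linear groups with reductive Zariski closure}\label{sec:linear}

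We shall use the main theorem of Brofferio and Schapira \cite{BS} in the
following case. If $\Gamma$ is a finitely generated subgroup of $\GL(d,\Q)$ and
$\mu$ satisfies (A2), then the Poisson boundary is the joint law of the
Oseledets flags over $\mathbb R$ and over the fields $\Q_p$. Only finitely many
of these flags are non-trivial.

\begin{proof}[Proof of Theorem~\ref{Thm:linear}]
Let $\bG$ be the Zariski closure of $\Gamma$, and $\fg_1,\dots,\fg_p$ the simple
ideals of its Lie algebra. Let $\pi_i$ be the adjoint action on $\fg_i$. It is
irreducible, and the Zariski closure of $\pi_i(\Gamma)$ is simple.

Suppose first that some element of $\pi_i(\Gamma)$ has a transcendental trace
$\tau$. The entries of $\pi_i(\Gamma)$ generate a finitely generated field $F$.
Complete $\tau$ to a transcendence basis $(\tau,\tau_2,\dots,\tau_r)$ of $F$,
and let $K$ be an algebraic closure of $\Q(\tau_2,\dots,\tau_r)$. By the
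Newton--Puiseux theorem, $F$ embeds into $K(\!(t)\!)$ in such a way that
$\tau=t^{-q}$ for some $q\ge1$, and its image is algebraic over $K(t)$. Since
$|\tau|>1$, the group $\pi_i(\Gamma)$ has an element with an eigenvalue of
absolute value greater than $1$. So it satisfies (B1)--(B3). Let $\xi^i$ be its
Oseledets flag.

Otherwise all traces are algebraic. By Burnside's theorem and the
non-degeneracy of the trace form, the $\overline\Q$-span of $\pi_i(\Gamma)$ is
a matrix algebra over $\overline\Q$. Thus $\pi_i(\Gamma)$ is conjugate to a
group with entries in a number field. By restriction of scalars it embeds into
some $\GL(D,\Q)$. Let $\xi^i$ be the collection of its real and $p$-adic
Oseledets flags.

In both cases $\xi^i$ is the Poisson boundary of the walk $\pi_i(R_n)$, by
Theorem~\ref{Thm:main} or by \cite{BS}. Let $\pi_0$ be the projection of $\bG$
to its abelianization. The group $\pi_0(\Gamma)$ has polynomial growth, so
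$H(\pi_0(R_n))=o(n)$ by (A2). The morphism $(\pi_0,\dots,\pi_p)$ has finite
kernel. Therefore
\[
H(R_n\mid\xi^1,\dots,\xi^p)\le O(1)+H(\pi_0(R_n))+\sum_{i=1}^pH(\pi_i(R_n)\mid\xi^i)=o(n),
\]
and we conclude by Theorem~\ref{thm:criterion}.
\end{proof}

\begin{rem}
Every completely reducible linear group has a finite index subgroup whose
Zariski closure is connected and reductive. If $\supp(\mu)$ generates the group
as a semigroup, the walk induced on this subgroup satisfies (A1) and (A2), and
has the same Poisson boundary \cite{F71}. So Theorem~\ref{Thm:linear} covers
these groups as well.
\end{rem}

\section{Degenerations: entropy and dimension}\label{sec:degeneration}

Let $(G,\mathsf m)$ and $(\rho_t)$ be as in Theorem~\ref{Thm:degeneration}. Put
$\mu_t=(\rho_t)_*\mathsf m$ and $\mu_\na=(\rho_\na)_*\mathsf m$. We rely on the
following results of \cite{DF}, which hold for non-elementary $\rho_\na$ under
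(A1) and (A2).
\begin{enumerate}[(a)]
\item The measure $\mu_\na$ has a unique stationary probability measure
$\nu_\na$ on the Berkovich projective line. It has no atom and gives full mass
to $\PP^1(\C(\!(t)\!))$. Moreover $\chi_\na>0$ \cite[\S3]{DF}.
\item For small $t\ne0$ the representation $\rho_t$ is non-elementary, and
$\chi(t)\sim\chi_\na\log|t|^{-1}$ \cite[\S4]{DF}.
\item There is a compact Hausdorff space $\PP^1_{\rm hyb}$, on which $G$ acts
by homeomorphisms. It contains equivariantly the Berkovich line and, for each
small $t\ne0$, the sphere $\PP^1(\C)$ with the action $\rho_t$. In this space
$\nu_t\to\nu_\na$ weakly as $t\to0$ \cite[\S6]{DF}.
\end{enumerate}
We also need Ledrappier's formula \cite{L83}. For a non-elementary random walk
on $\SL(2,\C)$ with finite first moment, Lyapunov exponent $\chi$ and
stationary measure $\nu$, the ratio $\log\nu(B(z,r))/\log r$ converges in
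$\nu$-probability to $h(\nu)/(2\chi)$ as $r\to0$. This limit is what we denote
by $\dim\nu$.

\begin{proof}[Proof of Theorem~\ref{Thm:degeneration}]
A non-elementary subgroup of $\SL(2,\C(\!(t)\!))$ contains two hyperbolic
elements without common fixed point. It is therefore unbounded and Zariski
dense, and Theorem~\ref{Thm:main} applies to $\rho_\na(G)$. The law of the
Oseledets line is stationary, so it equals $\nu_\na$ by (a). Thus $\nu_\na$ is
the Poisson boundary and $h(\nu_\na)=h$. This number is positive, because a
hyperbolic element cannot preserve a probability measure without atoms.

For Radon probability measures on a compact Hausdorff space, the
Donsker--Varadhan formula reads
\[
D(\vartheta'\,\|\,\vartheta)=\sup_\varphi\Big(\int\varphi\,d\vartheta'-\log\int e^\varphi\,d\vartheta\Big),
\]
where $\varphi$ ranges over continuous functions. So relative entropy is lower
semicontinuous for weak convergence. By (c), \eqref{eq:furstenberg} and Fatou's
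lemma,
\[
\liminf_{t\to0}h(\nu_t)\ge h(\nu_\na)=h.
\]
On the other hand $\rho_t(G)$ is a quotient of $\rho_\na(G)$, so that
\[
h(\nu_t)\le h(\mu_t)\le h(\mu_\na)=h.
\]
Hence $h(\nu_t)$ and $h(\mu_t)$ both tend to $h$. Finally, by Ledrappier's
formula and (b),
\[
\dim\nu_t=\frac{h(\nu_t)}{2\chi(t)}\sim\frac{h}{2\chi_\na\log|t|^{-1}}.\qedhere
\]
\end{proof}

\end{document}
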